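\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cor}{cor}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\divi}{div}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbf A}
\newcommand{\gm}{\mathbb G_m}
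\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\fP}{\mathfrak P}
\newcommand{\ol}{\overline}
\newcommand{\sym}[2]{\left(\frac{#1}{#2}\right)}

\title[Strong approximation and non-split tori]{Strong approximation on log K3 surfaces containing a non-split torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a smooth, geometrically simply connected surface over a number field which contains a torsor under a torus $T$ as an open subset. The action of $T$ need not extend to $U$. We prove that the Brauer--Manin obstruction is the only obstruction to the integral Hasse principle and to strong approximation on $U$, provided that $T$ has infinitely many integral points. We prove an analogue for log Calabi--Yau varieties of any dimension. The results are unconditional, and they apply over $\Z$ because $T$ may be non-split. They cover affine cubic surfaces, such as certain twists of Markoff surfaces, on which every curve has only finitely many integral points. They also give the integral Hasse principle for a family of forms of degree $d$ in $d$ variables, for every $d\geq 4$.
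\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Colliot-Th\'el\`ene and Xu \cite{CTX} showed that the Brauer group of a variety restricts its integral points. The basic question is whether there are any other restrictions. Let $k$ be a number field and let $S$ be a finite set of places containing the archimedean ones. A $k$-variety $U$ satisfies \emph{strong approximation with Brauer--Manin obstruction off $S$} if the image of $U(\A_k)^{\Br}$ in $U(\A_k^S)$ lies in the closure of $U(k)$. In that case the Brauer--Manin obstruction decides, for every $\cO_S$-model of $U$, whether there is an integral point and which congruences integral points can satisfy. This property is known for tori \cite{Harari}, for many homogeneous spaces \cite{CTX,BD}, and for their equivariant partial compactifications \cite{CX,Cao}.

The question is much less well understood for log K3 surfaces, and in particular for affine cubic surfaces. Brauer groups have been computed for sums of three cubes by Colliot-Th\'el\`ene and Wittenberg \cite{CTW}, and for Markoff surfaces by Colliot-Th\'el\`ene, Wei and Xu \cite{CTWX} and by Loughran and Mitankin \cite{LM}. Alfaraj \cite{Alf} determined the geometric Brauer group of the complement of any singular hyperplane section of a smooth cubic surface, and found a transcendental obstruction to strong approximation. However, the Brauer group does not always suffice: counterexamples were given by Harpaz \cite{Hz1} and, for Markoff surfaces, in \cite{GS,CTWX,LM}. In the positive direction, Harpaz \cite{Hz2} gave sufficient conditions for the existence of integral points on certain conic bundles, and Ghosh and Sarnak \cite{GS} proved the Hasse principle for almost all Markoff surfaces. Results on infinitude, density and the Hilbert property can be found in \cite{Beu,HT,Coc,KL}. The main tools in these works are families of conics and infinite groups of automorphisms.

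Over $\ol k$, a log K3 surface whose boundary is a cycle of rational curves contains an open torus. The torus action does not extend to the surface. We show that if such an open subset is defined over $k$ and the torus has enough integral points, then the Brauer--Manin obstruction is the only one. For a torus $T$, let $T(\cO_S)$ be the group of $k$-points lying in the maximal compact subgroup of $T(k_v)$ for all $v\notin S$.

\begin{thm}\label{thm:main}
Let $U$ be a smooth geometrically integral $k$-variety such that $\ol U$ is simply connected. Suppose that $U$ contains a dense open subset $V$ which is a torsor under a $k$-torus $T$, and that one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $\dim U=2$ and $T(\cO_S)$ is infinite.
\item The $T$-invariant volume form on $V$ does not vanish along any divisor of $U$, and $T(\cO_S)$ is Zariski dense in $T$.
\end{enumerate}
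Then $U$ satisfies strong approximation with Brauer--Manin obstruction off $S$.
\end{thm}

The condition on the volume form holds for log Calabi--Yau varieties with a toric model. The hypothesis on $T(\cO_S)$ in (i) cannot be dropped (Remark \ref{rem:sharp}). For non-split tori it can hold with $\cO_S=\Z$, and this leads to the following result.

\begin{thm}\label{thm:cubic}
Let $X$ be a smooth cubic surface over $k$ containing a Galois-stable set of six pairwise skew lines. Let $H$ be a hyperplane section of one of the following types.
\begin{enumerate}[label=(\roman*)]
\item $\ol H$ consists of three Galois-conjugate lines with no common point.
\item $\ol H$ is an irreducible nodal cubic, and the field of definition of its branches at the node is neither $\Q$ nor an imaginary quadratic field.
\end{enumerate}
Then $U=X\setminus H$ satisfies strong approximation with Brauer--Manin obstruction off the archimedean places.
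\end{thm}

In case (i) every curve on $U$ has only finitely many integral points (Remark \ref{rem:curves}), so that methods based on conics are unavailable. We know of no earlier strong approximation theorem for log K3 surfaces with this property. Explicit examples are obtained by twisting the Markoff equation.

\begin{cor}\label{cor:markoff}
Let $K$ be a cubic field of discriminant $\Delta$, and let $m\in\Q$ be such that $\Delta m(m-4)$ is a non-zero square. Then the surface
\[
\Tr_{K/\Q}(\xi^2)-\Nm_{K/\Q}(\xi)=m
\]
satisfies strong approximation with Brauer--Manin obstruction off $\infty$.
\end{cor}

For instance, $K=\Q(\sqrt[3]{3})$ and $m=1$ give the equation
\[
x^3+3y^3+9z^3-9xyz=3x^2+18yz-1,
\]
which has the solution $(-1,1,0)$. Its integer solutions are therefore dense in its Brauer--Manin set away from $\infty$, and they are Zariski dense.

Our last result concerns equations whose degree equals the number of variables.

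\begin{thm}\label{thm:forms}
Let $K$ be a number field of degree $n\geq3$, and let $\Nm(\mathbf x)=l_1(\mathbf x)\cdots l_n(\mathbf x)$ be its norm form in some $\Q$-basis. Let $F(\mathbf x)$ be a form of degree $n+1$ over $\Q$. Assume that $F$ is non-zero at each point of $\mathbb P^{n-1}$ at which $n-1$ of the $l_i$ vanish, and that the restriction of $F$ to $l_1=0$ is not a proper power over $\ol\Q$. Then for every $c\in\Q^\times$ the hypersurface
\[
z\Nm(\mathbf x)+F(\mathbf x)=c
\]
satisfies strong approximation off $\infty$. In particular, an integral form which is equivalent over $\Q$ to $z\Nm+F$ represents every non-zero integer that it represents over all $\Z_p$.
\end{thm}

The varieties that we treat are rational over $k$. Our results say nothing about sums of three cubes or about non-rational Markoff surfaces.

We outline the proof of Theorem \ref{thm:main}. A descent theorem of Cao \cite{Cao} lets us replace $T$ by a quasi-trivial torus. We then look for a point of this torus which is a product of large powers of norms of prime elements $\pi_j$. Integrality at $\pi_j$ is a congruence modulo a high power of $\pi_j$, and we solve it in three stages. A power residue condition is met by the choice of the primes; this is where the Brauer group enters. The congruence modulo any fixed power of $\pi_j$ is met by the choice of the exponents. The rest is met by multiplying by units.

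Several ingredients have well-known antecedents. Primes $q$ for which $q-1$ has almost no small prime factors are used as in the work of Gupta and Murty \cite{GM} and Heath-Brown \cite{HB} on Artin's conjecture. The use of units to solve congruences at auxiliary primes goes back at least to Cooke and Weinberger \cite{CW}. For non-split tori the power residue conditions involve the spins of the $\pi_j$, in the sense of Friedlander, Iwaniec, Mazur and Rubin \cite{FIMR}. We need no information on the distribution of spins: the relevant character sums either cancel by a bilinear estimate of the kind used in \cite{FIMR}, or are evaluated by a Brauer class.

\medskip
\noindent\textbf{Notation.} Varieties are separated. We write $\Gamma_k=\Gal(\ol k/k)$ and $\ol U=U\times_k\ol k$. We write $\Br_1(U)$ for the kernel of $\Br(U)\to\Br(\ol U)$ and $\Br_0(U)$ for the image of $\Br(k)$. The adeles of $k$ are denoted by $\A_k$, and $\A_k^S$ is obtained by omitting the places of $S$. The letters $\ell$ and $q$ denote rational primes.

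\section{The universal torsor and its Brauer group}\label{sec:torsor}

In this section we reduce Theorem \ref{thm:main} to a statement about varieties containing a quasi-trivial torus (Lemmas \ref{lem:torsor} and \ref{lem:descent}). We then construct the Brauer classes needed in the proof (Proposition \ref{prop:brauer}).

\subsection{Reduction to a quasi-trivial torus}
Let $\Psi$ be a finite $\Gamma_k$-set with orbits $\Psi_1,\dots,\Psi_h$. Let $R$ be the torus with character group $\Z^\Psi$ and coordinates $(x_\psi)_{\psi\in\Psi}$. Then $R=R_1\times\dots\times R_h$, where $R_i\cong\Res_{k_\psi/k}\gm$ for $\psi\in\Psi_i$ and $k_\psi$ is the field of definition of $\psi$. Let $R_0$ be the identity component of the Zariski closure of $R(\cO_S)$.

\begin{defn}\label{def:adm}
A smooth geometrically integral $k$-variety $Y$ containing $R$ as an open subset is \emph{admissible} if the following hold.
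\begin{enumerate}[label=(A\arabic*)]
\item The divisors $D_\psi=\divi(x_\psi)$ on $\ol Y$ are prime and distinct, and they are the only prime divisors contained in $\ol Y\setminus\ol R$.
\item Let $Z_\psi\subset\gm^{\Psi\setminus\{\psi\}}$ be the closure of the image of $D_\psi$ under the rational map $(x_\varphi)_{\varphi\ne\psi}$. The orbits can be numbered so that, for all $i$ and $\psi\in\Psi_i$, the variety $Z_\psi$ is either the whole torus, or a hypersurface which is not stable under translation by $R_0R_1\cdots R_{i-1}$.
\end{enumerate}
\end{defn}

By (A1), the $x_\psi$ are regular on $\ol Y$, and we have $\ol k[Y]^\times=\ol k^\times$ and $\Pic\ol Y=0$. The open set on which all the $x_\psi$ are invertible maps to $R$ by a morphism which is the identity on $R$. Since $Y$ is separated, this open set equals $R$.

\begin{lem}\label{lem:torsor}
Let $U$ be as in Theorem \ref{thm:main}, with $U(\A_k)^{\Br}\neq\emptyset$. Then there is a torsor $Y\to U$ under a torus $G$ all of whose twists are admissible.
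\end{lem}

\begin{proof}
The Brauer--Manin obstruction on a smooth compactification is the only obstruction to the Hasse principle for $V$ \cite[Corollaire 8.7]{San}. Hence we may identify $V$ with $T$. Let $E_\psi$, $\psi\in\Psi$, be the prime divisors in $\ol U\setminus\ol T$. As $\Ho^1(\ol U,\mu_n)=0$ for all $n$, the units on $\ol U$ are constant and $\Pic\ol U$ is torsion-free. Thus the exact sequence $0\to\widehat T\to\Z^\Psi\to\Pic\ol U\to0$ is dual to an exact sequence of tori
\[
1\to G\to R\xrightarrow{\ \rho\ }T\to1 .
\]
We recall the local description of a universal torsor \cite[\S2.3]{CTS}. The divisors $E_\psi$ define an $R$-torsor over $U$ whose restriction to $T$ is $T\times R$, and on which $\divi(x_\psi)$ is the preimage of $E_\psi$. The morphism $(t,r)\mapsto t^{-1}\rho(r)$ extends to this torsor, because its composite with every character of $T$ has trivial divisor. Its fibre $Y$ over $1$ is a $G$-torsor over $U$. The restriction of $Y$ to $T$ is $R$, and (A1) holds. The restriction to $T$ of a twist of $Y$ is an $R$-torsor over $k$, so it is isomorphic to $R$ by Hilbert's Theorem 90. Over $\ol k$ this isomorphism only rescales the coordinates. It is therefore enough to prove (A2) for $Y$.

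Let $\rho_\psi$ be the restriction of $\rho$ to the $\psi$-th factor $\gm$. It is non-trivial, since otherwise $U\dashrightarrow T$ would be defined at the generic point of $E_\psi$, contrary to separatedness. The map to $\ol T/\rho_\psi(\gm)$ is defined at this generic point. Let $Z'_\psi$ be the closure of the image of $E_\psi$. As $Z_\psi$ is $G$-stable, it is the preimage of $Z'_\psi$. Let $T_0$ be the identity component of the Zariski closure of $T(\cO_S)$. Since $\rho$ has a section up to isogeny, we have $\rho(R_0)=T_0$.

In case (i), $Z'_\psi$ is either a point or all of $\ol T/\rho_\psi(\gm)$. If $T_0=T$, then (A2) follows. Otherwise $\dim T_0=1$. Since $\rho$ is surjective, we may number the orbits so that $\rho_\psi(\gm)\neq \ol T_0$ for $\psi\in\Psi_1$. Then $T_0$ acts transitively on $\ol T/\rho_\psi(\gm)$ for these $\psi$, and $\rho(R_0R_1)=T$. Again (A2) follows.

In case (ii) we have $T_0=T$, and we must show that $Z'_\psi$ has codimension at most $1$. Choose a basis $t_1,\dots,t_d$ of $\widehat T$ with $t_2,\dots,t_d$ trivial on $\rho_\psi$. Choose local coordinates $s,z_2,\dots,z_d$ at a general point of $E_\psi=\{s=0\}$. Suppose that the codimension is at least $2$. Then the matrix $(\partial\log t_i/\partial z_j)_{i,j\geq2}$ has corank at least $2$ along $E_\psi$. Its determinant is thus divisible by $s^2$, and every coefficient of $d\log t_2\wedge\dots\wedge d\log t_d$ is divisible by $s$. As $d\log t_1$ is a constant multiple of $ds/s$ plus a regular form, the volume form $\bigwedge_i d\log t_i$ vanishes along $E_\psi$. This is a contradiction.
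\end{proof}

\begin{lem}\label{lem:descent}
In Lemma \ref{lem:torsor}, every point of $U(\A_k)^{\Br}$ lifts to a point of $Y'(\A_k)^{\Br}$ for some twist $Y'$ of $Y$.
\end{lem}

\begin{proof}
Let $a\colon G\times Y'\to Y'$ be the action, and let $p_1,p_2$ be the projections. A class $\beta\in\Br(Y')$ is called \emph{invariant} if $a^*\beta-p_2^*\beta\in p_1^*\Br(G)$. Cao's theorem \cite[Th\'eor\`eme 5.9]{Cao} applies to any torsor under a connected linear group over a smooth geometrically integral variety. It states that an adelic point of the base which is orthogonal to the Brauer group lifts to an adelic point of some twist which is orthogonal to all invariant classes. So it suffices to show that every $\beta$ is invariant.

Subtract from $a^*\beta-p_2^*\beta$ the pullback by $p_1$ of its restriction to $G\times\{1\}$. The resulting class $\gamma$ vanishes on $G\times\{1\}$ and on $\{1\}\times Y'$. Since $\Ho^1(\ol{Y'},\mu_n)=0$ for all $n$, the K\"unneth formula shows that $\Br(\ol G\times\ol{Y'})$ is generated by the pullbacks from the two factors. Hence $\gamma$ is algebraic. The varieties $\ol G\times\ol{Y'}$ and $\ol G$ have the same units and have trivial Picard groups, so $\Br_1(G\times Y')=p_1^*\Br_1(G)$. Therefore $\gamma=0$.
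\end{proof}

\subsection{Brauer classes}\label{sub:brauer}
Let $Y$ be admissible. Choose a finite Galois extension $L_0/\Q$ containing all the $k_\psi$. Choose a positive integer $w$, divisible by $12$ and by the primes ramified in $L_0$, with the following property: for every $\ell$, the image of an inertia group of $L_0$ above $\ell$ under the $\ell$-adic cyclotomic character contains $(1+w\Z_\ell)\cap\Z_\ell^\times$. Put $L=L_0(\mu_w)$. This field is totally complex, and local class field theory gives
\begin{equation}\label{eq:norms}
\Nm_{L/\Q}\bigl((\cO_L\otimes\Z_\ell)^\times\bigr)=(1+w\Z_\ell)\cap\Z_\ell^\times\qquad\text{for all }\ell .
\end{equation}
Let $\Gamma=\Gal(L/k)$ and let $\chi\colon\Gamma\to(\Z/w)^\times$ be the cyclotomic character. Fix a generator $\iota$ of $\Z/w(-1)=\Hom(\mu_w,\Z/w)$. For $f,f'\in L(Y)^\times$ put $(f,f')=\iota\cup f\cup f'\in\Br(L(Y))$.

For $\psi\in\Psi$, let $M_\psi$ be the group of maps $m\colon\Psi\to\Z/w$ such that $m(\psi)=0$ and $\prod_{\varphi\neq\psi}x_\varphi^{m(\varphi)}$ is a $w$-th power in $\ol k(D_\psi)$. Let $\mathcal B$ be the finite group of maps $b\colon\Psi\times\Psi\to\Z/w$ satisfying
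\[
b(\psi,\varphi)=-b(\varphi,\psi),\qquad b(g\psi,g\varphi)=\chi(g)^{-1}b(\psi,\varphi),\qquad b(\psi,\cdot)\in M_\psi
\]
for all $\psi,\varphi\in\Psi$ and $g\in\Gamma$. Fix a total order on $\Psi$.

\begin{prop}\label{prop:brauer}
For each $b\in\mathcal B$ there is a class $\beta_b\in\Br(Y)$ whose restriction to $L(Y)$ is
\[
\sum_{\psi<\varphi}b(\psi,\varphi)\,(x_\psi,x_\varphi)+\sum_\psi\theta_{b,\psi}\cup x_\psi
\]
for some $\theta_{b,\psi}\in\Ho^1(L,\Z/w)$.
\end{prop}

\begin{proof}
We first descend the first sum to $\Br(R)$, one Galois orbit of pairs $\{\psi,\varphi\}$ at a time (compare Demeio's work on Brauer groups of tori \cite{Dem}). Let $F\subset F'$ be the fields of definition of the unordered and the ordered pair. Then $c=b(\psi,\varphi)\iota$ lies in $\Ho^0(F',\Z/w(-1))$. It suffices to descend $c\cup x_\psi\cup x_\varphi$ to $\Br(R_F)$, as we may then corestrict to $k$.

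There is nothing to do if $F'=F$. Otherwise $F'=F(\delta)$ with $\delta^2\in F$, and conjugation sends $c$ to $-c$. Put
\[
t=x_\psi+x_\varphi\in F[R],\qquad \gamma=\Cor_{F'/F}\bigl(c\cup(x_\psi/\delta)\bigr)\in\Ho^1(R_F,\Z/w).
\]
On the divisor $t=0$ the function $x_\psi/\delta$ is defined over $F$. As $\Cor_{F'/F}(c)=0$, the class $\gamma$ vanishes on this divisor. By purity, $\gamma\cup t\in\Br(R_F)$. Its restriction to $F'$ is
\[
c\cup(-x_\psi/x_\varphi)\cup(x_\psi+x_\varphi)=c\cup x_\psi\cup x_\varphi,
\]
by the Steinberg relation. This gives the required class in $\Br(R)$.

The residue of this class along $D_\psi$ is geometrically trivial, because $b(\psi,\cdot)\in M_\psi$. It therefore comes from some $\theta\in\Ho^1(k_\psi,\Z/w)$. We remove it by adding $\pm\Cor_{k_\psi/k}(\theta\cup x_\psi)$, for one $\psi$ in each orbit. By (A1) and purity, the result lies in $\Br(Y)$.
\end{proof}

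\section{Prime elements}\label{sec:primes}

In this section we construct large sets of prime elements of $L$ and prove two estimates for them. Put $n=[L:\Q]$, and write $\sym{\cdot}{\cdot}$ for the $w$-th power residue symbol of $L$. We fix an embedding $\mu_w\subset\mathbb C^\times$.

Let $M$ be a positive multiple of $w^2$. We call $\alpha\in\prod_{\ell\mid M}(\cO_L\otimes\Z_\ell)^\times$ \emph{generic} if $\Nm_{L/\Q}(\alpha)-1\in w\Z_\ell^\times$ for all $\ell\mid M$. The real parameter $B$ is large. Implied constants may depend on $L$ and $M$.

\begin{lem}\label{lem:sieve}
There is a $\delta>0$ such that, for every generic $\alpha$, there is a set $\cP\subset\cO_L$ with $|\cP|\gg B/(\log B)^2$ and the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each $\pi\in\cP$ is congruent to $\alpha$ modulo $M$, and its conjugates are $O(B^{1/n})$.
\item The norms $q=\Nm_{L/\Q}(\pi)$ are distinct primes in $(B,2B]$.
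\item For each such $q$, the number $(q-1)/w$ is an integer with no prime factor below $B^\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
The ray class field of $L$ modulo $M$ is Galois over $\Q$ and unramified outside $M$. Let $\sigma$ be the Artin symbol of the ray class of $\alpha$, and let $\mathcal Q$ be the set of rational primes whose Frobenius class contains $\sigma$. Every $q\in\mathcal Q$ is the norm of some $\pi\equiv\alpha\pmod M$. In particular $(q-1)/w$ is an integer prime to $M$. After multiplying $\pi$ by a unit congruent to $1$ modulo $M$, we obtain (i).

The theorem of Murty and Murty \cite{MM} (see also \cite{Th}) gives an $\eta>0$ such that, for every $A>0$,
\[
\sum_{\substack{d\leq B^\eta\\ (d,M)=1}}\left|\#\{q\in\mathcal Q\cap(B,2B]:q\equiv1\bmod d\}-\frac{\#(\mathcal Q\cap(B,2B])}{\phi(d)}\right|\ll_A\frac{B}{(\log B)^A}.
\]
Now sift the numbers $q-1$ by the primes $\ell\nmid M$ below $B^\delta$. For small $\delta$, the fundamental lemma of the sieve \cite[Corollary 6.10]{FI} leaves $\gg B/(\log B)^2$ primes $q$.
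\end{proof}

Both parts of the next lemma use the standard device of multiplying several primes together to obtain a long variable.

\begin{lem}\label{lem:estimates}
Let $\cP,\cP'$ be sets as in Lemma \ref{lem:sieve}, and put $r=3n$.
\begin{enumerate}[label=(\roman*)]
\item Let $q\leq2B$ and let $W$ be a subgroup of $(\cO_L/q^2)^\times$ of index at least $B^\delta$. Then $O(B^{1-\delta/r})$ elements of $\cP$ reduce into $W$.
\item Let $c\colon\Gamma\to\Z/w$ be a non-zero map. If $|a_\pi|,|a'_{\pi'}|\leq1$, then
\[
\sum_{\substack{\pi\in\cP,\ \pi'\in\cP'\\ \Nm\pi\neq\Nm\pi'}}a_\pi a'_{\pi'}\prod_{g\in\Gamma}\sym{g\pi'}{\pi}^{c(g)}\ll B^{2-1/(2r)}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Identify $\cO_L$ with $\Z^n$. Every product of $r$ elements of $\cP$, or of $\cP'$, lies in a cube $C$ of side $\asymp B^3$, so that $|C|\asymp B^r$. By unique factorisation of ideals, each element of $C$ is such a product in at most $r!$ ways.

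(i) Since $q^2\ll B^3$, only $O(B^{r-\delta})$ elements of $C$ reduce into $W$. Now take $r$-th roots.

(ii) For $\pi\in\cP$ of norm $q$, put $\lambda_\pi(y)=\prod_g\sym{gy}{\pi}^{c(g)}$ if $y$ is prime to $q$, and $\lambda_\pi(y)=0$ otherwise. The primes $g^{-1}\pi$ are distinct, so $\lambda_\pi$ is a non-principal character modulo $q$. For distinct $\pi_1,\pi_2\in\cP$, the character $\lambda_{\pi_1}\ol{\lambda_{\pi_2}}$ is non-principal modulo $q_1q_2\ll B^2$. Its sum over $C$ is therefore $O(B^{r-1})$. Hence, for any $\epsilon_\pi$ of modulus $1$,
\[
\sum_{y\in C}\Bigl|\sum_{\pi}\epsilon_\pi\lambda_\pi(y)\Bigr|^2\ll B\cdot B^r+B^2\cdot B^{r-1}\ll B^{r+1}.
\]
Put $s_\pi=\sum_{\pi'}a'_{\pi'}\lambda_\pi(\pi')$, and choose $\epsilon_\pi$ with $|s_\pi|^r=\epsilon_\pi s_\pi^r$. Expanding $s_\pi^r$ and applying the Cauchy--Schwarz inequality in $y$, we obtain $\sum_\pi|s_\pi|^r\ll B^{r+1/2}$. H\"older's inequality gives $\sum_\pi|s_\pi|\ll B^{2-1/(2r)}$.
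\end{proof}

\section{Strong approximation}\label{sec:proof}

In this section we prove the following theorem. Together with Lemmas \ref{lem:torsor} and \ref{lem:descent}, it implies Theorem \ref{thm:main}.

\begin{thm}\label{thm:adm}
Every admissible variety $Y$ satisfies strong approximation with Brauer--Manin obstruction off $S$.
\end{thm}

We begin with two local lemmas. The first interprets the invariants of the classes $\beta_b$ as power residue symbols. The second moves a point which is nearly integral to an integral one.

\subsection{Preliminaries}
Keep the notation of \S\ref{sub:brauer}. Let $\Sigma\supset S$ be the set of places of $k$ above a finite set of places of $\Q$ containing the divisors of $w$. We take $\Sigma$ so large that the following hold.
\begin{itemize}
\item $Y$ has a smooth separated $\cO_\Sigma$-model $\cY$ containing the $\cO_\Sigma$-torus $R$ as an open subscheme, and $x_\psi$ is regular on $\cY$ over the $\Sigma$-integers of $k_\psi$.
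\item The classes $\beta_b$ extend to $\cY$, and the $\theta_{b,\psi}$ are unramified outside $\Sigma$.
\end{itemize}
In particular $\beta_b$ vanishes on $\cY(\cO_v)$ for $v\notin\Sigma$. Let $\cD_\psi$ be the locus in $\cY$ where $x_\psi=0$, $dx_\psi\neq0$, and the other coordinates are invertible. It is a smooth model of a dense open subset of $D_\psi$.

Call a prime $\fP$ of $L$ \emph{good} if it does not lie above $\Sigma$ and its norm $q$ is prime. If $v$ is the place of $k$ below it, then $k_v=L_\fP=\Q_q$. We use $\fP$ to identify $R(k_v)$ with $(\Q_q^\times)^\Psi$.

\begin{lem}\label{lem:symbols}
After enlarging $\Sigma$, for each $\psi\in\Psi$ and each good $\fP$ there is a homomorphism $c_{\psi,\fP}\colon M_\psi\to\mu_w$ with the following properties. For $y\in R(k_v)$ such that $x_\varphi(y)$ is a unit for all $\varphi\neq\psi$, put
\[
e_{\psi,\fP}(m,y)=c_{\psi,\fP}(m)^{-1}\prod_{\varphi\neq\psi}\sym{x_\varphi(y)}{\fP}^{m(\varphi)}\qquad(m\in M_\psi).
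\]
\begin{enumerate}[label=(\roman*)]
\item We have $e_{\psi,\fP}(m,y)=1$ for all $m\in M_\psi$ if and only if there is a $\bar z\in\cD_\psi(\F_q)$ such that $x_\varphi(y)/x_\varphi(\bar z)$ is a $w$-th power in $\F_q$ for all $\varphi\neq\psi$.
\item If $x_\psi(y)$ is a uniformiser and $b\in\mathcal B$, then
\[
\inv_v\beta_b(y)=\pm\tfrac1w\,\iota\bigl(e_{\psi,\fP}(b(\psi,\cdot),y)\bigr),
\]
where the sign depends only on the normalisation of $\inv_v$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Extracting $w$-th roots of the $x_\varphi$ defines a torsor over $\cD_\psi$ under $A=\mu_w^{\Psi\setminus\{\psi\}}$. By Kummer theory, its geometric components form a torsor under the quotient $\Hom(M_\psi,\mu_w)$ of $A$. This remains true modulo $\fP$ once $\Sigma$ is large. Let $c_{\psi,\fP}$ be the element by which Frobenius permutes the components. The power residue symbols of a point $\bar z\in\cD_\psi(\F_q)$ form its Frobenius element in $A$, which maps to $c_{\psi,\fP}$. Conversely, the twist of the torsor by any element of $A$ above $c_{\psi,\fP}$ has geometrically irreducible components. For large $q$ it has an $\F_q$-point by the Lang--Weil estimate, so this element occurs.

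(ii) By Proposition \ref{prop:brauer} and the formula for the tame symbol, the two sides differ by a constant independent of $y$. By Hensel's lemma, a point of $\cD_\psi(\F_q)$ lifts to some $y\in\cY(\cO_v)$ with $x_\psi(y)$ a uniformiser. Both sides vanish at this $y$.
\end{proof}

\begin{lem}\label{lem:lift}
Let $\fP$ be good and let $u\in(1+q\Z_q)^\Psi$. Suppose that $Z_\psi$ is the whole torus, or is a hypersurface not stable under $u$. Then every $\bar z\in\cD_\psi(\F_q)$ lifts to a point $z\in\cD_\psi(\Z_q)$ with the following property. There is an open polydisc $\mathcal N\subset\Z_q^\Psi$ about $(x_\varphi(z))_\varphi$ such that, for each $y\in\mathcal N\cap R(k_v)$, we have $yu^a\in\cY(\cO_v)$ for some $a\in\Z_q$.
\end{lem}

\begin{proof}
Suppose that $Z_\psi$ is a hypersurface, given by an irreducible Laurent polynomial $f$. Let $\partial$ be the invariant vector field with coordinates $(\log u_\varphi)_{\varphi\neq\psi}$. If $\partial$ were tangent to $Z_\psi$, then $f$ would divide $\partial f$. On comparing Newton polytopes, we would find that $\partial f/f$ is constant. All the monomials of $f$ would then take the same value at $u$, and $u$ would stabilise $Z_\psi$. Hence $\partial$ is transverse to $Z_\psi$ at a general point.

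The map $D_\psi\dashrightarrow Z_\psi$ is generically smooth, and $dx_\psi\neq0$ on $\cD_\psi$. So in either case the map
\[
\cY(\Z_q)\times\Z_q\to\Z_q^\Psi,\qquad (z',a)\mapsto\bigl(x_\varphi(z')u_\varphi^{-a}\bigr)_\varphi
\]
is a submersion at $(z,0)$ for all $z\in\cD_\psi(\Z_q)$ outside a proper Zariski closed subset. The lifts of $\bar z$ are Zariski dense, so we may choose $z$ among them. The image of the map then contains a polydisc $\mathcal N$ about $(x_\varphi(z))_\varphi$. Finally, if $(z',a)$ maps to $y\in R(k_v)$, then no $x_\varphi(z')$ vanishes. Thus $z'\in R(k_v)$ and $z'=yu^a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:adm}}
Let $(P_v)\in Y(\A_k)^{\Br}$. We may assume that $P_v\in\cY(\cO_v)$ for $v\notin\Sigma$, and that we are given open neighbourhoods $\Omega_v$ of $P_v$ for $v\in\Sigma\setminus S$. We seek a $k$-point lying in these $\Omega_v$, and in $\cY(\cO_v)$ for all $v\notin\Sigma$. Whenever a place is added to $\Sigma$, we put $\Omega_v=\cY(\cO_v)$.

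After a small perturbation at the places of $\Sigma$, and after replacing $P_v$ by $1\in R(\cO_v)$ at the other places, we have $(P_v)\in R(\A_k)$ and
\begin{equation}\label{eq:BM}
\sum_{v\in\Sigma}\inv_v\beta_b(P_v)=0\qquad\text{for all }b\in\mathcal B .
\end{equation}
This is all that we use of the Brauer--Manin condition.

Fix a set $\Psi^*$ of representatives for the orbits in $\Psi$. For $\psi\in\Psi^*\cap\Psi_i$, let $\nu_\psi\colon\Res_{L/k}\gm\to R_i\subset R$ be the norm map from $L$ to $k_\psi$. Thus
\[
x_\varphi(\nu_\psi(a))=\prod_{g\in\Gamma,\ g\psi=\varphi}g(a)\qquad(a\in L^\times).
\]

\medskip
\noindent\textbf{Step 1: normalising the adelic point.}
Let $\psi\in\Psi^*$. The subgroup
\[
k_\psi^\times\cdot\Nm_{L/k_\psi}\bigl(\widehat\cO_L^\times\times(L\otimes\mathbb R)^\times\bigr)
\]
of the ideles of $k_\psi$ is open and of finite index. It contains the local units outside $\Sigma$. By Chebotarev's theorem, there is an arbitrarily large degree one prime $\mathfrak p$ of $k_\psi$ such that the idele $x_\psi((P_v))$, multiplied by a uniformiser at $\mathfrak p$, lies in this subgroup. Let $v$ be the place of $k$ below $\mathfrak p$. By the Lang--Weil estimate and Hensel's lemma, some point of $\cY(\cO_v)$ reduces into $\cD_\psi(\F_{\mathfrak p})$ and has a uniformiser at $\mathfrak p$ as its coordinate $x_\psi$. Replace $P_v$ by this point, and add to $\Sigma$ all places with the same residue characteristic. This preserves \eqref{eq:BM}.

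After doing so for each $\psi\in\Psi^*$, we obtain $y_0\in R(k)$ and $\alpha_\psi\in\widehat\cO_L^\times$ such that
\[
P_v=y_0\prod_{\psi\in\Psi^*}\nu_\psi(\alpha_\psi)_v\qquad\text{for all finite }v.
\]
Moreover $P_v$ and $y_0$ lie in the same connected component of $R(k_v)$ for archimedean $v$. Note that $y_0\in R(\cO_v)$ for $v\notin\Sigma$. From now on $\Sigma$ is fixed.

At the primes $\ell$ below $\Sigma$, we now write $\alpha_\psi=\prod_{j\in J_\psi}\alpha_j$ with $|J_\psi|\geq|\Psi|+2$ and with every $\alpha_j$ generic in the sense of \S\ref{sec:primes}. This is possible for the following reason. By \eqref{eq:norms}, being generic at $\ell$ means having non-trivial image in a certain quotient group, of order $\ell$ if $\ell\mid w$ and of order $\ell-1$ otherwise. For $\ell\neq2$ this order is at least $3$, so every element is a product of $t$ non-trivial elements for each $t\geq2$. For $\ell=2$ the same holds for all $t\geq 2$ of the correct parity.

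Let $J$ be the disjoint union of the $J_\psi$. For $j\in J_\psi$ write $\psi_j=\psi$ and $\nu_j=\nu_\psi$. Let $M$ be a high power of the product of the primes below $\Sigma$. If $\pi_j\in\cO_L$ and $\pi_j\equiv\alpha_j\pmod M$ for all $j$, then the point
\begin{equation}\label{eq:y}
y=y_0\prod_{j\in J}\nu_j(\pi_j)
\end{equation}
lies in $\Omega_v$ for $v\in\Sigma\setminus S$. By \eqref{eq:BM} it also satisfies
\begin{equation}\label{eq:BMy}
\sum_{v\in\Sigma}\inv_v\beta_b(y)=0\qquad\text{for all }b\in\mathcal B .
\end{equation}

\medskip
\noindent\textbf{Step 2: choosing the primes.}
Let $\cP_j$ be the set given by Lemma \ref{lem:sieve} for $\alpha_j$. For $\pi_j\in\cP_j$, let $q_j$ be its norm, let $v_j$ be the place of $k$ below it, and put $n_j=q_j(q_j-1)/w$. All prime factors of $n_j$ are at least $B^\delta$. We claim that for large $B$ there is a tuple $(\pi_j)\in\prod_j\cP_j$ with the following properties.
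\begin{enumerate}[label=(\alph*)]
\item The $n_j$ are pairwise coprime.
\item For each $j$ and each $\ell\mid n_j$, the elements $\nu_l(\pi_l)$ with $l\neq j$ generate $R(\cO_{v_j})$ modulo $\ell$-th powers.
\item We have $e_{\psi_j,\pi_j}(m,y)=1$ for all $j$ and $m\in M_{\psi_j}$, with $y$ as in \eqref{eq:y}.
\end{enumerate}
There are $\gg B^{|J|}(\log B)^{-2|J|}$ tuples in all. We may therefore neglect any quantity which is $O(B^{|J|-\eta})$ for some $\eta>0$.

The number of pairs $(\pi_j,\pi_l)$ with $(n_j,n_l)>1$ is $\ll\sum_{\ell\geq B^\delta}(B/\ell)^2\ll B^{2-\delta}$. So (a) fails for a negligible number of tuples.

For (b), fix $\pi_j$ and one of the $O(1)$ primes $\ell\mid n_j$. Modulo $\ell$-th powers, the group $R(\cO_{v_j})$ is $\bigoplus_i\F_\ell^{\Psi_i}$. Since $q_j$ splits completely in $L$, for $\psi\in\Psi^*\cap\Psi_i$ the map $\nu_\psi$ induces a surjection $(\cO_L/q_j^2)^\times\to\F_\ell^{\Psi_i}$. Choose the $\pi_l$ with $l\in J_\psi\setminus\{j\}$ one at a time. As long as those already chosen span a proper subspace of $\F_\ell^{\Psi_i}$, Lemma \ref{lem:estimates}(i) shows that only $O(B^{1-\delta/r})$ choices of the next one fail to enlarge the span. As $|J_\psi|>|\Psi_i|$, property (b) also fails for a negligible number of tuples.

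It remains to show that (c) holds for a positive proportion of the tuples with distinct $q_j$. The indicator function of (c) is the average, over $\mathbf m=(m_j)\in\prod_jM_{\psi_j}$, of
\[
E(\mathbf m)=\prod_{j\in J}e_{\psi_j,\pi_j}(m_j,y).
\]
We show that, for each $\mathbf m$, either the sum of $E(\mathbf m)$ over the tuples is negligible, or $E(\mathbf m)=1$ for every tuple. This suffices, as $E(\mathbf 0)=1$.

By \eqref{eq:y}, $E(\mathbf m)$ is a product of roots of unity each depending on a single $\pi_j$, and of one factor
\[
\prod_{g\in\Gamma}\sym{g\pi_l}{\pi_j}^{m_j(g\psi_l)}\sym{g^{-1}\pi_j}{\pi_l}^{m_l(g^{-1}\psi_j)}
\]
for each pair $\{j,l\}$ of distinct indices. The spins $\sym{g\pi_j}{\pi_j}$ occur only in the factors of the first kind. By power reciprocity and Galois equivariance,
\[
\sym{g^{-1}\pi_j}{\pi_l}=\epsilon\sym{\pi_l}{g^{-1}\pi_j}=\epsilon\sym{g\pi_l}{\pi_j}^{\chi(g)^{-1}}.
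\]
Here $\epsilon$ is a product of Hilbert symbols at primes dividing $w$. As $M$ is a high power, $\epsilon$ depends only on $g$, $\alpha_j$ and $\alpha_l$. Up to a constant, the factor attached to $\{j,l\}$ is thus
\[
\prod_{g\in\Gamma}\sym{g\pi_l}{\pi_j}^{c_{jl}(g)},\qquad c_{jl}(g)=m_j(g\psi_l)+\chi(g)^{-1}m_l(g^{-1}\psi_j).
\]

\smallskip
\emph{Case 1: some $c_{jl}$ with $j\neq l$ is non-zero.} Fix all the primes other than $\pi_j$ and $\pi_l$. The remaining sum has the shape considered in Lemma \ref{lem:estimates}(ii). Hence the sum of $E(\mathbf m)$ is negligible.

\smallskip
\emph{Case 2: all $c_{jl}$ with $j\neq l$ vanish.} Then
\[
\chi(g)^{-1}m_j(g^{-1}g'\psi_l)=-\chi(g')^{-1}m_l(g'^{-1}g\psi_j)\qquad(g,g'\in\Gamma,\ j\neq l).
\]
The right-hand side depends on $(g,j)$ only through $g\psi_j$. Since each $J_\psi$ has at least three elements, we can always take $l$ different from two given indices. It follows that
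\[
b(g\psi_j,\varphi)=\chi(g)^{-1}m_j(g^{-1}\varphi)
\]
is a well-defined skew-symmetric function on $\Psi\times\Psi$. It belongs to $\mathcal B$, and $b(\psi_j,\cdot)=m_j$. The point $y$ lies in $R(\cO_v)$ for all $v\notin\Sigma$ other than the $v_j$. So global reciprocity and \eqref{eq:BMy} give $\sum_j\inv_{v_j}\beta_b(y)=0$. At $\pi_j$, the coordinate $x_{\psi_j}(y)$ is a uniformiser and the other coordinates are units. By Lemma \ref{lem:symbols}(ii), we conclude that $E(\mathbf m)=1$.

This proves the claim. We fix a tuple satisfying (a)--(c). We take $B$ so large that no $n_j$ has a prime factor in common with $w$, or with the order of the maximal compact subgroup of $R(k_v)$ for any $v\in\Sigma\setminus S$. (These profinite groups have orders involving only finitely many primes.)

\medskip
\noindent\textbf{Step 3: choosing the exponents.}
Let $j\in J$, with $\psi_j\in\Psi_i$. We first choose an element $u_j\in R(k)$. If $Z_{\psi_j}$ is the whole torus, put $u_j=1$. Otherwise, consider a finite set of generators of $R(\cO_S)$, together with the $\nu_l(\pi_l)$ for which $\psi_l\in\Psi_1\cup\dots\cup\Psi_{i-1}$. The conjugates of $\Nm_{L/k_{\psi_l}}(\pi_l)$ over $k$ are multiplicatively independent. Hence the Zariski closure of the group generated by all these elements contains $R_0R_1\cdots R_{i-1}$. By (A2), one of the elements has no positive power stabilising $Z_{\psi_j}$. Let $u_j$ be its $(q_j-1)$-th power. At $\pi_j$ it lies in $(1+q_j\Z_{q_j})^\Psi$.

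By (c) and Lemma \ref{lem:symbols}(i), we may apply Lemma \ref{lem:lift} to obtain $z_j\in\cD_{\psi_j}(\Z_{q_j})$ and a polydisc $\mathcal N_j$, adapted to $u_j$, such that $x_\varphi(z_j)/x_\varphi(y)$ is a $w$-th power in $\Z_{q_j}^\times$ for all $\varphi\neq\psi_j$.

Now $\Z_{q_j}^\times$ is the product of $\mu_w$ and of pro-$\ell$ groups with $\ell\mid n_j$. The ratios $x_\varphi(z_j)/x_\varphi(y)$ have trivial component in $\mu_w$. By (b), for each $\ell\mid n_j$ their pro-$\ell$ components are those of a product of the $\nu_l(\pi_l)$ with exponents in $\Z_\ell$. By (a), each $\ell$ occurs for at most one $j$. We can therefore assemble these exponents into a vector $(f_l)\in\widehat\Z^J$, equal to zero at all primes not dividing $\prod_jn_j$, such that
\[
x_\varphi(y)\prod_{l\in J}x_\varphi(\nu_l(\pi_l))^{f_l}=x_\varphi(z_j)\quad\text{in }\Z_{q_j}^\times,\qquad\text{for all }j\text{ and }\varphi\neq\psi_j .
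\]
For $v\in\Sigma\setminus S$ we have $\nu_l(\pi_l)^{f_l}=1$ in $R(k_v)$, by the choice of $B$. Choose large positive integers $f'_l$ close to the $f_l$ in $\widehat\Z$, and put
\[
y'=y\prod_{l\in J}\nu_l(\pi_l)^{f'_l}\in R(k).
\]
The coordinate $x_{\psi_j}(y')$ has valuation $1+f_j'$ at $\pi_j$, so it is close to $x_{\psi_j}(z_j)=0$. Hence $y'$ lies in $\mathcal N_j$ for every $j$, and in $\Omega_v$ for every $v\in\Sigma\setminus S$.

\medskip
\noindent\textbf{Step 4: making the point integral.}
We treat the indices $j$ one at a time, first those with $\psi_j\in\Psi_h$, then those with $\psi_j\in\Psi_{h-1}$, and so on. Suppose that the current point lies in every $\Omega_v$, in $\cY(\cO_{v_l})$ for the indices $l$ already treated, and in $\mathcal N_l$ for the others. Let $j$ be the next index. By Lemma \ref{lem:lift}, multiplication by $u_j^a$ moves the point into $\cY(\cO_{v_j})$ for some $a\in\Z_{q_j}$. As $\cY(\cO_{v_j})$ is open, we may take $a$ to be a positive integer. We may also require $a$ to be divisible by any given integer prime to $q_j$.

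By (a) and the choice of $B$, we can thus make $u_j^a$ arbitrarily close to $1$ at the places of $\Sigma\setminus S$ and at the $v_l$ with $l\neq j$, with one exception. If $u_j$ is a power of $\nu_l(\pi_l)$, then its coordinate $x_{\psi_l}$ is divisible by $\pi_l$. In that case $l$ belongs to an earlier orbit than $j$, so it has not yet been treated, and making this coordinate smaller keeps the point in $\mathcal N_l$. All the conditions are therefore preserved.

At the end we have a point of $R(k)$ lying in every $\Omega_v$ and in every $\cY(\cO_{v_j})$. At all remaining places outside $\Sigma$ it lies in $R(\cO_v)\subset\cY(\cO_v)$. This proves Theorem \ref{thm:adm}, and with it Theorem \ref{thm:main}. \hfill\qed

\begin{rem}\label{rem:dense}
For $U$ as in Theorem \ref{thm:main}, the group $\Br(U)/\Br_0(U)$ is finite. Indeed, $\Pic\ol U$ is a lattice, and $\Br(\ol U)$ embeds in $\Br(\ol V)\cong\bigwedge^2\widehat T\otimes\Q/\Z(-1)$, which has finitely many Galois invariants. So if a model $\mathcal U$ has an $\cO_S$-point, then $\mathcal U(\cO_S)$ is dense in $\prod_{v\notin S'}\mathcal U(\cO_v)$ for some finite set $S'$. In particular, it is Zariski dense.
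\end{rem}

\begin{rem}\label{rem:sharp}
The surface $xyz=x+y+1$ over $\Q$ is smooth and geometrically simply connected, and it contains $\gm^2$. It has integer points, but all of them satisfy $|x|\leq2$, $|y|\leq2$ or $z=0$. By the argument of Remark \ref{rem:dense}, the conclusion of Theorem \ref{thm:main} fails for $S=\{\infty\}$. It holds as soon as $S$ contains a prime.
\end{rem}

\section{Affine cubic surfaces and norm form equations}

In this section we deduce the remaining results of the introduction.

\subsection{Proof of Theorem \ref{thm:cubic}}
Contracting the six lines gives a morphism $X\to X_0$ to a Severi--Brauer surface. No component of $\ol H$ is contracted: in case (i), if one were contracted then all three would be, although they meet. Each contracted line therefore meets $H$ once, transversally. So the image $H_0$ of $H$ is geometrically a plane cubic isomorphic to $\ol H$, and it contains the six blown-up points. In particular $X_0\setminus H_0$ is an open subset of $U$. We use the fact that a $k$-form $V$ of the variety $\gm^2$ is a torsor under the torus with character group $\ol k[V]^\times/\ol k^\times$.

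In case (i), take $V=X_0\setminus H_0$. It is a torsor under $T=(\Res_{K/k}\gm)/\gm$, where $K$ is the cubic extension over which one of the three lines is defined. The unit rank of $K$ exceeds that of $k$, so $T$ has infinitely many integral points.

In case (ii), the node is a $k$-point, so $X_0\cong\mathbb P^2_k$. Let $k'$ be the field of definition of the branches. Let $V$ be the complement of $H_0$ and of the two tangent lines at the node. Over $k'$ the curve $H_0$ is given by a form $f=t\xi\xi'+f_3(\xi,\xi')$, and $(\xi/\xi',f/\xi^3)$ is an isomorphism from $V_{k'}$ to $\gm^2$. The corresponding torus $T$ is split if $k'=k$, and is isogenous to $\Res_{k'/k}\gm$ otherwise. It has infinitely many integral points because $k'$ has infinitely many units.

In both cases $\pi_1(\ol U)$ is a quotient of $\pi_1(\ol V)$, so it is abelian. The units on $\ol U$ are constant and $\Pic\ol U$ is torsion-free \cite[Lemmas 2.2 and 2.3]{Alf}. Hence $\ol U$ is simply connected, and Theorem \ref{thm:main}(i) applies. \hfill\qed

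\begin{rem}\label{rem:curves}
In case (i) every closed point of $H$ has degree divisible by $3$. So every geometrically integral closed curve in $U$ has at least three geometric points at infinity. By Siegel's theorem, every curve on $U$ has finitely many integral points.
\end{rem}

\subsection{Proof of Corollary \ref{cor:markoff}}
In terms of the conjugates $\xi_1,\xi_2,\xi_3$ of $\xi$, the surface is
\[
\xi_1^2+\xi_2^2+\xi_3^2-\xi_1\xi_2\xi_3=m .
\]
As $m\neq0,4$, its projective closure is smooth. The section at infinity consists of three conjugate lines with no common point. Choose $\lambda\in\ol\Q$ with $(\lambda+\lambda^{-1})^2=m$, so that $\lambda^2\neq\pm1$. The six lines
\[
\xi_i=\epsilon(\lambda+\lambda^{-1}),\qquad \xi_{i+1}=\epsilon\lambda\,\xi_{i+2}\qquad(i\in\Z/3,\ \epsilon=\pm1)
\]
lie on the surface. Their points at infinity are distinct. Two lines with the same $i$ lie in parallel planes, and two lines with different $i$ could meet only if $\lambda^2=1$. So the lines are pairwise skew.

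This set of lines is unchanged by $\lambda\mapsto-\lambda$ and by cyclic permutations of the $\xi_i$. A transposition of the $\xi_i$ has the same effect on it as $\lambda\mapsto\lambda^{-1}$. Now $\lambda^2-\lambda^{-2}$ is a square root of $m(m-4)$. By hypothesis, an element of $\Gamma_\Q$ therefore inverts $\lambda^2$ exactly when it induces an odd permutation of the embeddings of $K$. Hence the set is Galois-stable, and Theorem \ref{thm:cubic}(i) applies. \hfill\qed

\subsection{Proof of Theorem \ref{thm:forms}}
The hypersurface $Y$ is smooth by Euler's identity. It is geometrically integral, and the locus $\Nm(\mathbf x)\neq0$ is $R=\Res_{K/\Q}\gm$. We use the $l_i$ as coordinates on $\ol R$, and write $F_i$ for the restriction of $F$ to $l_i=0$.

Since the form $F_i$ is not a proper power, the polynomial $F_i-c$ is irreducible. The divisor of $l_i$ is $D_i=\{l_i=0,\ F_i=c\}$, so (A1) holds, with $Z_i=\{F_i=c\}$. By hypothesis, $F_i-c$ contains the monomials $1$ and $l_j^{n+1}$ for all $j\neq i$. The stabiliser of $Z_i$ in $\gm^{n-1}$ is therefore finite. On the other hand, $R_0$ is non-trivial because $n\geq3$. It lies in the norm one torus, so it maps injectively to $\gm^{n-1}$. Hence (A2) holds.

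By Theorem \ref{thm:adm}, it remains to show that $\Br(Y)=\Br_0(Y)$. By (A1), we have $\Br_1(Y)=\Br_0(Y)$. A class in $\Br(\ol Y)\subset\Br(\ol R)$ killed by $e$ is a sum of symbols $\sum_{i<j}b_{ij}(l_i,l_j)_e$, with $(b_{ij})$ an alternating matrix over $\Z/e$. Its residue along $D_i$ vanishes, so $\prod_{j\neq i}l_j^{b_{ij}}$ is an $e$-th power in $\ol\Q(D_i)$. As $n\geq3$, the restriction of $F$ to $l_i=l_j=0$ is a non-zero form. So the divisor of $l_j$ on $D_i$ is non-empty and smooth, and no other coordinate vanishes on any of its components. It follows that $b_{ij}=0$. Thus $\Br(\ol Y)=0$. Since $Y(\mathbb R)\neq\emptyset$, the theorem follows. \hfill\qed

\begin{thebibliography}{99}

\bibitem{Alf} A. Alfaraj, \emph{Brauer groups of certain affine cubic surfaces}, arXiv preprint, 2025.

\bibitem{Beu} F. Beukers, \emph{Integral points on cubic surfaces}, CRM Proc. Lecture Notes \textbf{19} (1999).

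\bibitem{BD} M. Borovoi and C. Demarche, \emph{Manin obstruction to strong approximation for homogeneous spaces}, Comment. Math. Helv. \textbf{88} (2013).

\bibitem{Cao} Y. Cao, \emph{Approximation forte pour les vari\'et\'es avec une action d'un groupe lin\'eaire}, Compos. Math. \textbf{154} (2018).

\bibitem{CX} Y. Cao and F. Xu, \emph{Strong approximation with Brauer--Manin obstruction for toric varieties}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem{Coc} S. Coccia, \emph{The Hilbert property for integral points of affine smooth cubic surfaces}, J. Number Theory \textbf{200} (2019).

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La descente sur les vari\'et\'es rationnelles, II}, Duke Math. J. \textbf{54} (1987).

\bibitem{CTWX} J.-L. Colliot-Th\'el\`ene, D. Wei and F. Xu, \emph{Brauer--Manin obstruction for Markoff surfaces}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{21} (2020).

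\bibitem{CTW} J.-L. Colliot-Th\'el\`ene and O. Wittenberg, \emph{Groupe de Brauer et points entiers de deux familles de surfaces cubiques affines}, Amer. J. Math. \textbf{134} (2012).

\bibitem{CTX} J.-L. Colliot-Th\'el\`ene and F. Xu, \emph{Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms}, Compos. Math. \textbf{145} (2009).

\bibitem{CW} G. Cooke and P. J. Weinberger, \emph{On the construction of division chains in algebraic number rings, with applications to $\mathrm{SL}_2$}, Comm. Algebra \textbf{3} (1975).

\bibitem{Dem} J. Demeio, \emph{The Brauer group of tori}, arXiv preprint.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de cribro}, Amer. Math. Soc., 2010.

\bibitem{FIMR} J. Friedlander, H. Iwaniec, B. Mazur and K. Rubin, \emph{The spin of prime ideals}, Invent. Math. \textbf{193} (2013).

\bibitem{GS} A. Ghosh and P. Sarnak, \emph{Integral points on Markoff type cubic surfaces}, Invent. Math. \textbf{229} (2022).

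\bibitem{GM} R. Gupta and M. R. Murty, \emph{A remark on Artin's conjecture}, Invent. Math. \textbf{78} (1984).

\bibitem{Harari} D. Harari, \emph{Le d\'efaut d'approximation forte pour les groupes alg\'ebriques commutatifs}, Algebra Number Theory \textbf{2} (2008).

\bibitem{Hz1} Y. Harpaz, \emph{Geometry and arithmetic of certain log K3 surfaces}, Ann. Inst. Fourier \textbf{67} (2017).

\bibitem{Hz2} Y. Harpaz, \emph{Integral points on log K3 surfaces}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem{HT} B. Hassett and Y. Tschinkel, \emph{Density of integral points on algebraic varieties}, in Rational points on algebraic varieties, Progr. Math. \textbf{199}, Birkh\"auser, 2001.

\bibitem{HB} D. R. Heath-Brown, \emph{Artin's conjecture for primitive roots}, Quart. J. Math. \textbf{37} (1986).

\bibitem{KL} J. Koll\'ar and J. Li, \emph{The Mordell--Schinzel conjecture for cubic diophantine equations}, arXiv:2412.12080.

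\bibitem{LM} D. Loughran and V. Mitankin, \emph{Integral Hasse principle and strong approximation for Markoff surfaces}, Int. Math. Res. Not. (2021).

\bibitem{MM} M. R. Murty and V. K. Murty, \emph{A variant of the Bombieri--Vinogradov theorem}, in Number theory (Montreal, 1985), CMS Conf. Proc. \textbf{7}, 1987.

\bibitem{San} J.-J. Sansuc, \emph{Groupe de Brauer et arithm\'etique des groupes alg\'ebriques lin\'eaires sur un corps de nombres}, J. Reine Angew. Math. \textbf{327} (1981).

\bibitem{Th} J. Thorner, \emph{Bounded gaps between primes in Chebotarev sets}, Res. Math. Sci. \textbf{1} (2014).

\end{thebibliography}
\end{document}
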